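\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LF}{\mathrm{L}}
\newcommand{\Hc}{\mathrm{H}_c}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Bez}{\operatorname{Bez}}

\begin{document}

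\title[L-functions of exponential sums over all subvarieties]{L-functions of Exponential Sums over All Subvarieties of Small Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11T23, 11L07, 11M38; Secondary 11M50, 14F20}

\keywords{Exponential sums, L-function, Weights, Singular varieties, Hilbert function, Power sums, Random matrices}

\begin{abstract}
We prove that almost every polynomial $f$ of large degree $d$ over a finite field gives square-root cancellation on all subvarieties of small degree at once. More precisely, let $Z\subset\A^n$ be any variety, singular or not, defined by equations of degree at most $\varepsilon d$. Then every zero and pole of the L-function of the exponential sum of $f$ over $Z$ has weight at most $\dim Z$. The same holds after all additive and multiplicative twists of degree at most $\varepsilon d$. The constant $\varepsilon$ depends only on $n$, and the field is arbitrary. The proof combines Tur\'an's power sum theorem, the linear Kneser theorem and the weak Lefschetz theorem. As an application, we find the typical size of non-degenerate toric exponential sums over a fixed field, and the Katz--Sarnak statistics of their zeros for test functions of small Fourier support.
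\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Fix a finite field $\F_q$ of characteristic $p$ and a nontrivial character $\psi:\F_p\to\mathbb{C}^*$. We write $\Tr_k:\F_{q^k}\to\F_p$ for the trace and $\Nm_k:\F_{q^k}\to\F_q$ for the norm. Put $R=\F_q[x_1,\ldots,x_n]$, and let $R_t$ be the space of polynomials of degree at most $t$. The subject of this paper is the exponential sum
\begin{equation}\label{eqS}
S_k(Z)=\sum_{x\in Z(\F_{q^k})}\chi\big(\Nm_k h(x)\big)\,\psi\big(\Tr_k(f(x)+g(x))\big),
\end{equation}
where $Z\subset\A^n$ is a closed subvariety, $f,g,h\in R$, and $\chi$ is a character of $\F_q^*$. We set $\chi(0)=0$ for every $\chi$. We regard $f$ as the phase and $g,h,\chi$ as a twist. The basic problem is to decide when $S_k(Z)=O(q^{k\dim Z/2})$.

Deligne proved this estimate for $Z=\A^n$ when the degree of the phase is prime to $p$ and its leading form is smooth \cite{De1}. Katz extended it to smooth $Z$ under transversality conditions at infinity \cite{Ka1}. Adolphson and Sperber \cite{AS}, Denef and Loeser \cite{DL} and Fu \cite{Fu} treated non-degenerate sums on a torus. When these hypotheses fail, the general estimates lose powers of $q$ \cite{Ka3}, and sums are usually handled one at a time. An example is the sum of Birch and Bombieri over a threefold \cite{BB}, whose weights and slopes were found by Chen and Lin \cite{CL}.

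Two kinds of results apply to arbitrary $Z$. The stratification theorems of Katz--Laumon and Fouvry--Katz give square-root cancellation for a generic linear phase \cite{KL,FK,BKW}. The exceptional phases depend on $Z$, and a good phase over $\F_q$ is guaranteed only when $q$ is large in terms of the degrees. In the other direction, Dvir's extractors use one phase for all varieties of bounded degree, but they rest on the estimate for curves, which saves a single factor $q^{1/2}$ \cite{Dv}.

Set
\begin{equation*}
\LF(Z,T)=\exp\left(\sum_{k=1}^{\infty}S_k(Z)\frac{T^k}{k}\right),
\end{equation*}
and let $\deg Z$ be the sum of the degrees of the components of $Z$ of top dimension. Our main theorem says that one phase gives the full saving on all $Z$ and for all twists, over any finite field.

\begin{Th}\label{thm1}
Let $n\geq1$ and $\varepsilon=(10n)^{-4n}$. There are constants $C$ and $d_0$, depending only on $n$, such that the following holds for every $q$, every $d\geq d_0$, and all $f\in R_d$ outside a subset of proportion at most $q^{-\varepsilon d}$.

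Let $Z\subset\A^n$ be the zero set of any subset of $R_{\varepsilon d}$, and let $m=\dim Z$. Let $g,h\in R_{\varepsilon d}$ and $\chi$ be arbitrary. Then every reciprocal zero and pole of $\LF(Z,T)$ has weight at most $m$. There are at most $Cd^n$ of them, and at most $C\deg(Z)\,d^m$ have weight $m$.
\end{Th}

\begin{Cor}
For such an $f$, and for all $Z,g,h,\chi$ as above and all $k\geq1$,
\begin{equation*}
|S_k(Z)|\leq C\deg(Z)\,d^m q^{km/2}+Cd^nq^{k(m-1)/2}.
\end{equation*}
\end{Cor}

No smoothness or transversality is assumed, and $p$ may divide $d$. Both ranges in the theorem are optimal up to the value of $\varepsilon$. For $n\geq2$ the conclusion fails for $Z=\{f=0\}$, which is defined in degree $d$. It also fails when $f$ is constant on a given line, and this happens for a proportion $q^{-d}$ of all $f$.

Because Theorem \ref{thm1} is uniform in $q$, it has a geometric form.

\begin{Th}\label{thm2}
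Let $d\geq d_0$. The affine space over $\Z$ of polynomials of degree at most $d$ has a closed subscheme $E$, of codimension at least $\varepsilon d$ in every characteristic, with the following property. If $f\in R_d$ does not lie in $E(\F_q)$, then $\LF(Z,T)$ has weights at most $\dim Z$ for trivial $\chi$ and all $Z,g,h$ as in Theorem \ref{thm1}.
\end{Th}

Thus a general $f\in\Z[x_1,\ldots,x_n]$ of degree $d$ has this property modulo all but finitely many primes.

The weights give the largest possible size of an exponential sum. Its actual size depends on the angles of the reciprocal roots, and control of all subvarieties gives access to these as well. Let $\Delta\subset\R^n$ be an $n$-dimensional integral polytope containing the origin. Let $\mathcal F_d$ be the set of non-degenerate Laurent polynomials over $\F_q$ with Newton polyhedron $d\Delta$. For $f\in\mathcal F_d$, the toric sum
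\begin{equation*}
S_k^*(f)=\sum_{x\in(\F_{q^k}^*)^n}\psi(\Tr_kf(x))
\end{equation*}
is bounded by $Nq^{nk/2}$, where $N=n!\Vol(\Delta)d^n$ is the number of reciprocal roots of its L-function. Write the roots of weight $n$ as $q^{n/2}e^{2\pi i\theta_j}$. A \emph{test function of support $\sigma$} is a real even Schwartz function $\phi$ whose Fourier transform $\widehat\phi(u)=\int\phi(x)e^{-2\pi ixu}dx$ vanishes for $|u|\geq\sigma$.

\begin{Th}\label{thm3}
Fix $q$ and $\Delta$. Choose $f$ uniformly in $\mathcal F_d$, and let $d\to\infty$ through values with $\mathcal F_d\neq\emptyset$.
\begin{enumerate}[(i)]
\item If $k\to\infty$ and $k=o(N)$, then $S_k^*(f)/\sqrt{kq^{nk}}$ tends in law to a standard Gaussian, complex if $p$ is odd and real if $p=2$.
\item For each $r$ there is $\sigma=\sigma(r,\Delta)>0$ such that, for $\phi$ of support $\sigma$, the first $r$ moments of $\sum_j\sum_{l\in\Z}\phi(N(\theta_j+l))$ tend to those of a Gaussian. If $p$ is odd, its mean is $\int\phi$ and its variance is $\int|u|\widehat\phi(u)^2du$. If $p=2$, the mean is $\int\phi+(-1)^n\phi(0)/2$ and the variance is doubled.
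\item There is $\sigma=\sigma(\Delta)>0$ such that, for $\phi$ of support $\sigma$, we have in mean square
\begin{equation*}
\frac1N\sum_{j\neq j'}\sum_{l\in\Z}\phi\big(N(\theta_j-\theta_{j'}+l)\big)\longrightarrow\int_\R\phi(x)\left(1-\frac{\sin^2\pi x}{\pi^2x^2}\right)dx .
\end{equation*}
\end{enumerate}
\end{Th}

These are the statistics of large unitary matrices when $p$ is odd. When $p=2$, they are those of symplectic matrices for odd $n$ and of orthogonal matrices for even $n$; see \cite{HR}. Katz and Sarnak predict such laws at fixed $q$ \cite{KS}, while monodromy methods require $q\to\infty$ \cite{Ka4}. At fixed $q$, sums in one variable were studied in \cite{BDFLS,En,EP}. In higher dimension, Poonen's sieve \cite{Po} gives the law of the $k$-th trace for fixed $k$; see \cite{Howe}. Theorem \ref{thm3} needs $k$ up to a multiple of $d^n$. It applies, for instance, to the polytope of \cite{CL} with $p\nmid d$.

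We now describe the proof of Theorem \ref{thm1}. We cut space into cells according to which polynomials of small degree vanish at a point. Suppose these polynomials span a space of dimension $\eta$ on a cell. By the linear Kneser theorem, $f$ takes independent values at points of the cell of degree up to a large multiple of $\eta$. A second moment then bounds $S_k$ for such $k$, on all cells together. There are too few of these $k$ to control all the roots. However, by induction on the dimension and the weak Lefschetz theorem, at most $\eta$ roots have excessive weight. Tur\'an's theorem shows that so few roots cannot cancel for all these $k$. The idea of reading weights from moments goes back to Hooley \cite{Ho}, and it has been used to bound exceptional loci in \cite{Xu,PS}. Our Betti number estimate adapts the method of Wan and Zhang \cite{WZ}.

The results have the following limits. They concern almost all $f$ and do not test a given phase, so they do not recover \cite{BB,CL}. They say nothing about slopes. Theorem \ref{thm3} confirms the Katz--Sarnak prediction only for small support.

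Section \ref{sec2} collects the tools on power sums, Betti numbers and Hilbert functions. Section \ref{sec3} contains the proofs of the three theorems. One proposition of commutative algebra is proved in the appendix.

\section{Preliminaries}\label{sec2}

Let $K$ be an algebraic closure of $\F_q$, and let $\T^n\subset\A^n$ be the torus. The \emph{size} of a Laurent polynomial is the largest value of $|v_1|+\cdots+|v_n|$ on its exponents $v$. Implied constants depend only on $n$ unless we say otherwise.

\subsection{Weights and power sums}\label{subsec21}

Let $F$ be a Laurent polynomial and $A\subset\T^n$ a constructible set, both defined over $\F_q$. Define $S_k(A)$ by \eqref{eqS} with $F$ in place of $f+g$. Let $\cL=\cL_\chi(h)\otimes\cL_\psi(F)$ be the corresponding $\ell$-adic sheaf of rank one on $\{h\neq0\}$. Cohomology is always taken over $K$. If $A$ is locally closed and $h$ has no zero on it, then $S_k(A)$ is the alternating trace of the $k$-th power of Frobenius on $\Hc^*(A,\cL)$. So for every $A$ there is a unique expression
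\begin{equation*}
S_k(A)=\sum_\alpha b_\alpha\alpha^k\qquad(k\geq1)
\end{equation*}
with distinct nonzero $\alpha$ and nonzero integers $b_\alpha$. We call the $\alpha$ the \emph{roots of $A$} and count them with multiplicity $|b_\alpha|$. They are the reciprocal zeros and poles of the L-function. The $b_\alpha$ are additive in $A$.

The roots are algebraic integers. By Deligne's theorem \cite{De2}, all complex conjugates of a root have the same absolute value $q^{w/2}$, where $w\in\Z\cap[0,2n]$ is its \emph{weight}. The eigenvalues on $\Hc^i$ have weight at most $i$.

From now on we put $\Lambda=100n^2$.

\begin{Lemma}\label{leTuran}
Let $\eta\geq1$ be an integer. Suppose that $A$ has at least one and at most $q^{(n+1)\eta}$ roots, and that at most $\eta$ of them have the largest weight $w$. Then there is an integer $j$ with $\Lambda\eta<j\leq(\Lambda+1)\eta$ such that some Galois conjugate of $S_j(A)$ has absolute value at least $q^{wj/2-j/8}$.
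\end{Lemma}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_r$ be the distinct roots of weight $w$, and put $u_j=\sum_lb_{\alpha_l}\alpha_l^j$. By the Vandermonde determinant, $u_i\neq0$ for some $1\leq i\leq r$. Since $u_i$ is an algebraic integer, we may conjugate and assume $|u_i|\geq1$.

Tur\'an's first main theorem \cite[Chapter 5]{Mo} says that if $|z_l|=1$ and $J\geq0$, then
\begin{equation*}
\max_{J<\nu\leq J+r}\Big|\sum_{l=1}^rc_lz_l^\nu\Big|\geq2^{-r}\binom{J+r}{r}^{-1}\Big|\sum_{l=1}^rc_l\Big| .
\end{equation*}
Take $z_l=\alpha_lq^{-w/2}$, $c_l=b_{\alpha_l}z_l^i$ and $J=\Lambda\eta-i$. Then $|\sum c_l|\geq q^{-n\eta}$ and $2^r\binom{J+r}{r}\leq(6\Lambda+6)^\eta$. For some $j$ in the stated range we get
\begin{equation*}
|u_j|\geq q^{wj/2}\,q^{-n\eta}(6\Lambda+6)^{-\eta}\geq2q^{wj/2-j/8},
\end{equation*}
because $2^{\Lambda/8-n}\geq12(\Lambda+1)$. The other roots contribute at most $q^{(n+1)\eta+(w-1)j/2}\leq q^{wj/2-j/8}$.
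\end{proof}

\subsection{Betti numbers}\label{subsec22}

We use the following known facts. All varieties in this subsection are over $K$.

\begin{enumerate}[(B1)]
\item \emph{Specialization} \cite{WZ}. Let $\pi:\mathcal X\to\A^1$ be an affine morphism and $\mathcal G$ a lisse sheaf on $\mathcal X$. Suppose $\mathcal X$ is cut out by $c\geq0$ equations in a smooth variety of pure dimension $m+1+c$. Then $\dim\Hc^m(\mathcal X_0,\mathcal G)\leq\dim\Hc^m(\mathcal X_s,\mathcal G)$ for all but finitely many $s$. Indeed, $\mathcal G[m+1]$ and $R\pi_!\mathcal G[m+1]$ lie in perverse degrees $\geq0$ by \cite[\S4.1]{BBD}. Hence $R^m\pi_!\mathcal G$ has no nonzero section of finite support.

\item \emph{Weak Lefschetz} (Deligne; see \cite[\S3.4]{Ka2}). Let $Y\subset\A^l$ be locally closed, affine and smooth of pure dimension $m\geq1$, and let $\mathcal G$ be lisse on $Y$. For a general hyperplane $\Pi$ and $i>m$, the space $\Hc^i(Y,\mathcal G)$ is a quotient of $\Hc^{i-2}(Y\cap\Pi,\mathcal G)(-1)$.

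\item \emph{Generic vanishing} \cite{KL}. Let $\mathcal P$ be a perverse sheaf on an affine open set $U\subset\A^l$. For a general linear form $\lambda$, we have $\Hc^i(U,\mathcal P\otimes\cL_\psi(\lambda))=0$ for $i\neq0$. It follows that the same holds for a general polynomial of any given positive degree.

\item \emph{Kummer twists} (Deligne; see \cite{Il}). Tensoring with $\cL_\chi(h)$, where $h$ is invertible, does not change the Euler characteristic of $\cL_\psi(F)$.

\item \emph{Katz's formula} \cite[Th\'eor\`eme 5.1.1]{Ka1}. Let $V\subset\A^l$ be a general complete intersection of degrees $\delta_1,\ldots,\delta_c$ and dimension $m=l-c$. Let $F$ be general of degree $d$ prime to $p$. Then $\Hc^i(V,\cL_\psi(F))=0$ for $i\neq m$, and the dimension for $i=m$ is, up to sign, the coefficient of $z^m$ in
\begin{equation*}
\frac{\delta_1\cdots\delta_c\,(1+z)^l}{(1+dz)(1+\delta_1z)\cdots(1+\delta_cz)} .
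\end{equation*}
\end{enumerate}

The next estimate gains a factor $d$ for each degree above the middle.

\begin{Prop}\label{propBetti}
Let $P_1,\ldots,P_c,Q,h$ be polynomials of degree at most $d$, with $h\mid Q$ and $\deg P_i\leq\delta_i$, where $1\leq\delta_i\leq d$. Let $F$ have size at most $d$, and put $m=n-c$. Let $Y$ be a smooth variety which is a union of $m$-dimensional irreducible components of
\begin{equation*}
X=\{x\in\T^n: P_1(x)=\cdots=P_c(x)=0,\ Q(x)\neq0\}.
\end{equation*}
Then $\Hc^i(Y,\cL)=0$ for $i<m$, and $\dim\Hc^{m+a}(Y,\cL)\ll\delta_1\cdots\delta_c\,d^{m-a}$ for $0\leq a\leq m$.
\end{Prop}

\begin{proof}
The vanishing holds because $Y$ is smooth and affine. Embed $\T^n$ in $\A^{n+1}$ by $x_0x_1\cdots x_n=1$. This adds one equation of degree $n+1$ and turns $F$ into a polynomial of degree at most $(n+2)d$. So it suffices to prove the estimate with $\T^n$ replaced by $\A^l$, where $l\leq n+1$, $m=l-c$ and $F$ is a polynomial. Cutting by $a$ general hyperplanes and using (B2), we reduce to $a=0$.

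Choose $d'\in\{d,d+1\}$ prime to $p$, and let $F'$ be a general polynomial of degree $d'$. Apply (B1) to $Y\times\A^1$, moving the phase along a line from $F$ to a general polynomial. With (B3) and (B4) this gives
\begin{equation*}
\dim\Hc^m(Y,\cL)\leq\dim\Hc^m(Y,\cL_\chi(h)\otimes\cL_\psi(F'))=\dim\Hc^m(Y,\cL_\psi(F')).
\end{equation*}

Next we pass from $Y$ to $X$. On the affine variety $U=\{Q\neq0\}$, the complex $(\Ql)_X[m]$ lies in perverse degrees $\geq0$. Let $\mathcal P$ be its perverse cohomology in degree $0$. By Artin's vanishing theorem,
\begin{equation*}
\Hc^m(X,\cL_\psi(F'))=\Hc^0(U,\mathcal P\otimes\cL_\psi(F')).
\end{equation*}
Away from the other components of $X$, the sheaf $\mathcal P$ equals $(\Ql)_Y[m]$. So the simple perverse sheaves $(\Ql)_{Y_i}[m]$, where the $Y_i$ are the components of $Y$, are constituents of $\mathcal P$. By (B3), the dimension of the right side is the sum of the contributions of the constituents. Hence
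\begin{equation*}
\dim\Hc^m(Y,\cL_\psi(F'))\leq\dim\Hc^m(X,\cL_\psi(F')).
\end{equation*}

Finally, by (B1) the last dimension does not decrease if we replace $P_i$, $Q$, $F'$ by general polynomials of degrees $\delta_i$, $d$, $d'$. Then $X$ is the complement of one general complete intersection in another, and (B5) gives the bound $O(\delta_1\cdots\delta_cd^m)$.
\end{proof}

The following consequence is in \cite{WZ} for trivial $\chi$.

\begin{Cor}\label{corBetti}
Let $A\subset\T^n$ be defined by any number of equations and one inequation $Q\neq0$, all of degree at most $d$. If $h$ and $F$ have size at most $d$, then $\sum_i\dim\Hc^i(A\cap\{h\neq0\},\cL)\ll d^n$.
\end{Cor}

\begin{proof}
Over $K$ we may replace the equations by $n+1$ general linear combinations $P_i$. Let $U=\{Qh\neq0\}\subset\T^n$. The sets $U\cap\{P_i\neq0\}$ cover $U\setminus A$. Proposition \ref{propBetti} with $c=0$ applies to $U$ and to all intersections of these sets. Now use the Mayer--Vietoris and excision sequences.
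\end{proof}

\subsection{Hilbert functions}\label{subsec23}

For a point or a subvariety $Y$ of $K^n$, let $I(Y)\subset R$ be its ideal and put
\begin{equation*}
H_Y(t)=\dim_{\F_q}R_t/(I(Y)\cap R_t).
\end{equation*}
For a point $x$, the function $H_x$ increases strictly until it reaches $\deg x=[\F_q(x):\F_q]$. In fact it grows at least linearly from any starting value.

\begin{Lemma}\label{leKneser}
For $x\in K^n$ and integers $t,\lambda\geq1$, we have $H_x(\lambda t)\geq\min\{\deg x,\ \lambda H_x(t)/2\}$.
\end{Lemma}

\begin{proof}
The linear Kneser theorem of Hou, Leung and Xiang \cite{HLX} says that nonzero $\F_q$-subspaces $V,W$ of a finite field satisfy
\begin{equation*}
\dim VW\geq\dim V+\dim W-\dim\operatorname{Stab}(VW).
\end{equation*}
Here $VW$ is the span of the products, and $\operatorname{Stab}(V)=\{y:yV\subset V\}$ is a subfield.

Let $V$ be the image of $R_t$ in $\F_q(x)$. Then $V^\lambda$ is the image of $R_{\lambda t}$. Suppose $V^\lambda\neq\F_q(x)$. Then $L=\operatorname{Stab}(V^\lambda)$ is a proper subfield. The $L$-space $W=LV$ contains $L$ and generates the field $\F_q(x)$, so $\dim W\geq2\dim L$. We have $W^\lambda=V^\lambda$, and therefore $\operatorname{Stab}(W^i)=L$ for $1\leq i\leq\lambda$. So $\dim W^{i}\geq\dim W^{i-1}+\frac12\dim W$ for $2\leq i\leq\lambda$, and the lemma follows.
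\end{proof}

\begin{Lemma}\label{leInd}
Let $x_1,\ldots,x_r\in K^n$ be pairwise non-conjugate points with $H_{x_i}(t)=\deg x_i$. If $r(t+1)\leq d$, then $R_d\to\prod_i\F_q(x_i)$ is surjective.
\end{Lemma}

\begin{proof}
Every monomial of degree $t+1$ is congruent modulo $I(x_j)$ to an element of $R_t$. Hence $I(x_j)$ is generated in degrees at most $t+1$. So for $i\neq j$ some element of $R_{t+1}$ vanishes at $x_j$ but not at $x_i$. Take the product of these elements over $j\neq i$, and multiply it by $R_t$.
\end{proof}

\begin{Def}
Let $e\geq1$. An irreducible closed $\F_q$-subvariety $Y\subset\A^n$ has level $e$ if it is an irreducible component of the zero set of a subset of $R_e$.
\end{Def}

We do not assume that $Y$ is geometrically irreducible. Its degree is the sum of the degrees of its geometric components.

\begin{Prop}\label{propGeo}
Let $Y$ have level $e$, dimension $m\geq1$ and degree $D$. Put $c=n-m$ and $C_0=10n^3$.
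\begin{enumerate}[(i)]
\item We have $H_Y(t)\leq D\binom{t+m}{m}$ for $t\geq0$, and $H_Y(t)\geq D\binom{t-2ne+m}{m}$ for $t\geq2ne$.
\item There are $G_1,\ldots,G_c,Q\in R_{C_0e}$ such that $\{G_1=\cdots=G_c=0,\ Q\neq0\}$ is a smooth dense open subset of $Y$.
\item There are polynomials $P_1,\ldots,P_c$ over $K$ and integers $1\leq\delta_i\leq e$, with $\deg P_i\leq\delta_i$ and $\delta_1\cdots\delta_c\ll D$, such that every geometric component of $Y$ is a component of $\{P_1=\cdots=P_c=0\}$.
\end{enumerate}
\end{Prop}

Statements of this kind are due to Chardin \cite{Ch}, Chardin--Philippon \cite{CP} and Walsh \cite{Wa}. The appendix gives a proof of the form needed here, valid in every characteristic.

\subsection{Non-degenerate toric sums}\label{subsec24}

The Newton polyhedron of a Laurent polynomial $f$ is the convex hull of its exponents and the origin. One calls $f$ \emph{non-degenerate} if, for each face not containing the origin, the sum of the terms of $f$ on that face has no critical point in $\T^n(K)$.

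\begin{Th}[Adolphson--Sperber \cite{AS}, Denef--Loeser \cite{DL}]\label{thmDL}
For $f\in\mathcal F_d$ we have $S_k^*(f)=(-1)^n\sum_{j=1}^N\alpha_j^k$, where each $\alpha_j$ has weight at most $n$. The number of $\alpha_j$ of weight less than $n$ is $O_\Delta(d^{n-1})$.
\end{Th}

The last assertion follows from the weight formula of Denef and Loeser; see also \cite[Theorem 0.4]{Fu}. That formula gives this number as a combination of the volumes of proper faces of $d\Delta$, with coefficients independent of $d$.

\section{Proof of the Main Theorems}\label{sec3}

We work on the torus and prove a statement slightly stronger than Theorem \ref{thm1}.

\begin{Def}
Two points $x,y\in\T^n(K)$ lie in the same $t$-cell if $I(x)\cap R_t=I(y)\cap R_t$. A $t$-set is a union of $t$-cells.
\end{Def}

There are finitely many $t$-cells. Each is defined over $\F_q$ and is open in the zero set of a subset of $R_t$. The $t$-sets form a Boolean algebra, and a $t$-set is a $t'$-set for $t'\geq t$.

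Put $e=\lceil\varepsilon d\rceil$. A \emph{twist} will now mean a quadruple $(\psi,\chi,g,h)$ with $\psi$ nontrivial and $g,h\in R_e$. We let $\psi$ vary so that the set of sums is stable under Galois conjugation.

\begin{Th}\label{thmT}
Let $M\geq1$, and let $d$ be large in terms of $n$ and $M$. Let $f_0$ be a Laurent polynomial over $\F_q$ of size at most $Md$. Then all $f\in f_0+R_d$, outside a subset of proportion at most $q^{-2\varepsilon d}$, have the following property. For every twist and every $e$-set $A$ of dimension $m$, the roots of $A$ have weight at most $m$, and $O_{n,M}(\deg(\overline A)\,d^m)$ of them have weight $m$.
\end{Th}

\subsection{Weights of $\LF(Z,T)$}\label{subsec31}

Throughout this subsection $d$ is large in terms of $n$ and $M$. We use one scale for each dimension:
\begin{equation*}
t_m=C_0^{\,n-m}e\qquad(0\leq m\leq n).
\end{equation*}
The choice of $\varepsilon$ gives
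\begin{equation}\label{eqscale}
4(\Lambda+1)t_0+2\leq d .
\end{equation}

Call an irreducible variety $Y$ of dimension $m\geq1$ \emph{admissible} if it has level $t_m$ and meets $\T^n$. For such a $Y$, of degree $D$, put $t=t_{m-1}$ and
\begin{equation*}
\eta=\eta(Y)=H_Y(t),\qquad Y^\circ=\{x\in\T^n(K):I(x)\cap R_t=I(Y)\cap R_t\}.
\end{equation*}
The $t$-cell $Y^\circ$ contains a dense open subset of $Y$. It is contained in $Y$ by Proposition \ref{propGeo}(ii), since $t=C_0t_m$. So $Y^\circ$ is open and dense in $Y$, and any one of its points determines $Y$. Proposition \ref{propGeo}(i) gives
\begin{equation}\label{eqeta}
\eta\geq\varepsilon dD\qquad\text{and}\qquad\eta\gg Dd^m .
\end{equation}

The cell $Y^\circ$ is defined by the equations $I(Y)\cap R_t$ and one inequation of degree at most $tq^\eta$. For the inequation, take the product of representatives of the nonzero classes in $R_t/(I(Y)\cap R_t)$. By Corollary \ref{corBetti} and \eqref{eqeta},
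\begin{equation}\label{eqB}
\sum_i\dim\Hc^i(Y^\circ,\cL)\leq q^{(n+1)\eta}
\end{equation}
for every $f$ and every twist with $h\notin I(Y)$. The same bound holds for constant coefficients, and so
\begin{equation}\label{eqcount}
\#Y^\circ(\F_{q^k})\leq q^{(n+1)\eta}q^{mk}\qquad(k\geq1).
\end{equation}

\begin{Lemma}\label{leCount}
The number of admissible $Y$ with given $m$ and $\eta$ is at most $2q^{n(2n+3)\eta}$.
\end{Lemma}

\begin{proof}
Let $\nu\leq D\leq\eta$ be the number of geometric components of $Y$. Choose a multiple $k$ of $\nu$ with $(2n+2)\eta<k\leq(2n+3)\eta$. The $k$-th power of Frobenius acts on $\Hc^{2m}(Y^\circ,\Ql)$ as the scalar $q^{mk}$. By \eqref{eqB},
\begin{equation*}
\#Y^\circ(\F_{q^k})\geq q^{mk}-q^{(n+1)\eta}q^{mk-k/2}>0 .
\end{equation*}
So $Y$ is determined by a point of $\F_{q^k}^n$ for some $k\leq(2n+3)\eta$.
\end{proof}

\begin{Prop}\label{propGood}
All $f\in f_0+R_d$, outside a subset of proportion at most $q^{-2\varepsilon d}$, satisfy
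\begin{equation}\label{eqgood}
|S_j(Y^\circ)|\leq q^{mj/2+j/4}
\end{equation}
for every admissible $Y$, every twist, and every $j$ with $\Lambda\eta<j\leq(\Lambda+1)\eta$. Here $m=\dim Y$ and $\eta=\eta(Y)$.
\end{Prop}

\begin{proof}
Fix $Y$, a twist and $j$, and choose $f$ uniformly. Write $S_j(Y^\circ)=S'+S''$, where $S'$ is the sum over the points of degree exactly $j$. By \eqref{eqcount},
\begin{equation*}
|S''|\leq2q^{(n+1)\eta}q^{mj/2}\leq\tfrac12q^{mj/2+j/4}.
\end{equation*}

Every $x\in Y^\circ$ has $H_x(t)=\eta$. If $\deg x=j$, Lemma \ref{leKneser} gives $H_x(2(\Lambda+1)t)=j$. By \eqref{eqscale} and Lemma \ref{leInd}, the values of $f$ at non-conjugate points of this kind are uniform and pairwise independent. So the terms of $S'$ have mean zero and are uncorrelated unless the points are conjugate. Hence
\begin{equation*}
\E|S'|^2\leq j\,\#Y^\circ(\F_{q^j})\leq jq^{(n+1)\eta}q^{mj}.
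\end{equation*}
By Chebyshev's inequality, \eqref{eqgood} fails with probability at most $4jq^{(n+1)\eta-j/2}$.

The sum over $Y^\circ$ depends on $g$ and $h$ only modulo $I(Y)$. So there are at most $q^{2\eta+2}$ twists to consider. By Lemma \ref{leCount}, the probability of some failure with given $m$ and $\eta$ is at most
\begin{equation*}
2q^{n(2n+3)\eta}\cdot q^{2\eta+2}\cdot\eta\cdot4(\Lambda+1)\eta\,q^{(n+1)\eta-\Lambda\eta/2}\leq q^{-3\eta}.
\end{equation*}
Now sum over $1\leq m\leq n$ and $\eta\geq\varepsilon d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}]
Let $f$ be as in Proposition \ref{propGood}. We prove the following statement by induction on $m$.
\begin{quote}
$(*_m)$ For every twist, the roots of every $t_m$-set of dimension at most $m$ have weight at most $m$.
\end{quote}
A finite set has only roots of weight $0$, so $(*_0)$ holds. Let $m\geq1$, assume $(*_{m-1})$, and put $t=t_{m-1}$. Fix a twist.

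We first treat the cell $Y^\circ$ of an admissible $Y$ of dimension $m$ with $h\notin I(Y)$. Take $G_i$ and $Q$ from Proposition \ref{propGeo}(ii), and put
\begin{equation*}
Y'=\{x\in\T^n:G_1=\cdots=G_c=0,\ Q\neq0,\ h\neq0\}=Y\cap\T^n\cap\{Qh\neq0\}.
\end{equation*}
This is a smooth $t$-set containing $Y^\circ$. The difference $Y'\setminus Y^\circ$ is a $t$-set of dimension less than $m$. By $(*_{m-1})$, the sets $Y^\circ$ and $Y'$ have the same roots of weight at least $m$.

Apply Proposition \ref{propBetti} to $Y'$, with the polynomials $P_i$ of Proposition \ref{propGeo}(iii). It gives
\begin{equation}\label{eqY}
\dim\Hc^{m+a}(Y',\cL)\ll_{n,M}Dd^{m-a}\qquad(0\leq a\leq m).
\end{equation}
A root of weight greater than $m$ can only come from $a\geq1$. So $Y^\circ$ has $O_{n,M}(Dd^{m-1})$ such roots. By \eqref{eqeta}, this number is at most $\eta$.

Suppose that $Y^\circ$ has a root of weight greater than $m$. By \eqref{eqB} we may apply Lemma \ref{leTuran} with some $w\geq m+1$. It gives an integer $j$ with $\Lambda\eta<j\leq(\Lambda+1)\eta$ and a conjugate twist for which
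\begin{equation*}
|S_j(Y^\circ)|\geq q^{mj/2+3j/8}.
\end{equation*}
This contradicts \eqref{eqgood}. So the roots of $Y^\circ$ have weight at most $m$. By \eqref{eqY}, the number of weight $m$ is $O_{n,M}(Dd^m)$.

Now let $A$ be a $t_m$-set of dimension at most $m$. We may remove the zeros of $h$ from $A$. Let $Y_1,\ldots,Y_s$ be the $m$-dimensional irreducible components of $\overline A$. Each is a component of the closure of a $t_m$-cell in $A$, so it is admissible. The cells $Y_i^\circ$ are disjoint and lie in $A$. Their complement in $A$ is a $t$-set of dimension less than $m$, and $(*_{m-1})$ applies to it. So the roots of $A$ have weight at most $m$, and $O_{n,M}(d^m\sum_i\deg Y_i)$ of them have weight $m$.

This proves $(*_m)$ and the count of roots of weight $m$. The count is trivial for $m=0$. Since every $e$-set is a $t_m$-set, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
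The space $\A^n$ is the disjoint union of $2^n$ coordinate tori, one of which is a point. The restriction of a uniform $f\in R_d$ to each of them is a uniform polynomial of degree at most $d$. Apply Theorem \ref{thmT} with $f_0=0$ on each torus of positive dimension, noting that $\varepsilon$ decreases with $n$. The exceptional proportion is at most $2^nq^{-2\varepsilon d}\leq q^{-\varepsilon d}$. The intersection of $Z$ with each torus is an $e$-set of dimension at most $m$. This gives the assertions on weights. The total number of roots is $O(d^n)$ by Corollary \ref{corBetti}.
\end{proof}

\subsection{The exceptional locus}\label{subsec32}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathbf R$ be the affine space over $\Z$ of polynomials of degree at most $d$. Let $\mathbf S$ be the affine space of tuples $(f,g,h,P_1,\ldots,P_s)$, where $f\in\mathbf R$, the other entries have degree at most $\varepsilon d$, and $s=\dim R_{\varepsilon d}$. Write $Z=\{P_1=\cdots=P_s=0\}$, and let $\pi$ be the family of the sets $Z\cap\{h\neq0\}$ over $\mathbf S$.

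By Noetherian induction, we partition $\mathbf S$ into finitely many integral locally closed subschemes $\Sigma$, each smooth over $\Z$ or over some $\F_p$, with the following properties.
\begin{enumerate}[(a)]
\item The dimension $m$ of $Z$ is constant on $\Sigma$, and the nonempty fibers of $\Sigma\to\mathbf R$ all have the same dimension.
\item For every $p$, the sheaves $R^i\pi_!\cL_\psi(f+g)$ are lisse on $\Sigma\otimes\F_p$. Here $\ell$ is a prime invertible on $\Sigma$.
\end{enumerate}
For a stratum of positive characteristic, (b) holds after shrinking by constructibility. For a stratum dominating $\operatorname{Spec}\Z$, we use the argument of \cite[Chapter 4]{Ka1}. After shrinking, the direct images with compact support of $\Ql$ under $f+g$ are lisse on a finite \'etale divisor in $\A^1_\Sigma$, and are lisse and tame on its complement. After tensoring with $\cL_\psi$, their Swan conductors are constant. So (b) follows from Deligne's semicontinuity theorem \cite{La}.

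Call $\Sigma$ \emph{small} if the closure of its image in $\mathbf R$ has codimension at least $\varepsilon d$ in every characteristic. Let $E$ be the union of these closures over the small strata.

Let $\Sigma$ be a stratum that is not small, and let $\Sigma_0$ be a connected component of some $\Sigma\otimes\F_p$. By (a), the image of $\Sigma_0$ has dimension $\rho>\dim R_d-\varepsilon d$. The irreducible constituents of the sheaves in (b) are pure \cite{De2}. Let $\mathcal V$ be the alternating sum of those of weight greater than $m$, viewed as a virtual representation of $\pi_1(\Sigma_0)$.

Suppose $\mathcal V\neq0$. Then its character is nonzero on a nonempty open subset of $\pi_1(\Sigma_0)$. By the Chebotarev density theorem, for infinitely many powers $q$ of $p$ there are $\gg_\Sigma q^{\dim\Sigma_0}$ points of $\Sigma_0(\F_q)$ at which Frobenius has nonzero trace on $\mathcal V$. At these points $\LF(Z,T)$ has a root of weight greater than $m$. By (a), they give $\gg_\Sigma q^\rho$ different polynomials $f$. For large $q$ this contradicts Theorem \ref{thm1}.

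So $\mathcal V=0$ on every stratum that is not small. Every tuple with $f\notin E$ lies in such a stratum, and the theorem follows.
\end{proof}

\subsection{Angles of the reciprocal roots}\label{subsec33}

For $f\in\mathcal F_d$, a constructible set $A\subset\T^n$ and $k\geq1$, put $\tau_k(A)=q^{-nk/2}S_k(A)$, with $g=0$ and $h=1$. We compare it with a random model. Let $\xi_x$ be independent uniform $p$-th roots of unity, indexed by the closed points $x$ of $\T^n$, and put
\begin{equation*}
\widetilde\tau_k(A)=q^{-nk/2}\sum_{x\in A,\ \deg x\mid k}\deg(x)\,\xi_x^{\,k/\deg x}.
\end{equation*}
We omit $A$ when $A=\T^n$. A negative index denotes the complex conjugate. In this subsection implied constants may depend on $\Delta$, $r$ and $\phi$, and $\|\cdot\|_r$ is the $L^r$ norm of a random variable.

\begin{Prop}\label{propModel}
For each $r\geq1$ there is $\sigma=\sigma(r,\Delta)>0$ such that
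\begin{equation*}
\E\,\tau_{k_1}\cdots\tau_{k_r}=\E\,\widetilde\tau_{k_1}\cdots\widetilde\tau_{k_r}+O(q^{-\sigma d})\qquad\text{for }0<|k_i|\leq\sigma N .
\end{equation*}
\end{Prop}

\begin{proof}
We may assume that $d$ is large. The cone over $\Delta$ contains a basis of $\Z^n$. After a monomial change of variables, there is therefore $\kappa>0$ such that the exponents of $R_{d'}$, with $d'=\lfloor\kappa d\rfloor$, lie in $(d/2)\Delta$. These exponents avoid the faces of $d\Delta$ that do not contain the origin. So $\mathcal F_d$ is a union of cosets of $R_{d'}$, and Theorem \ref{thmT} applies to each coset with $d'$ in place of $d$.

Put $k_0=\lfloor d'/2r\rfloor-1$. For each $k\leq\sigma N$ we remove a set $W_k$ so that
\begin{equation}\label{eqreg}
H_x(k_0)=\deg x\qquad\text{for all }x\in U_k(\F_{q^k}),\quad\text{where }U_k=\T^n\setminus W_k .
\end{equation}
For $k\leq k_0$ take $W_k=\emptyset$. For $k>k_0$, let $e_k$ be the largest integer with $\dim R_{e_k}\leq k/4n$. Let $W_k$ be the union of the zero sets in $\T^n$ of the nonzero elements of $R_{e_k}$. Every $x\in U_k$ has
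\begin{equation*}
H_x(e_k)=\dim R_{e_k}\geq\frac{k}{4n(n+1)} .
\end{equation*}
We have $1\leq e_k\ll\sigma^{1/n}d$. So for small $\sigma$ we get $8n(n+1)e_k\leq k_0$ and $e_k\leq\varepsilon d'$. Now \eqref{eqreg} follows from Lemma \ref{leKneser}.

By \eqref{eqreg} and Lemma \ref{leInd}, the values of $f$ at any $2r$ distinct closed points occurring in the sums $\tau_k(U_k)$ are independent and uniform. So the $\tau_k(U_k)$ and the $\widetilde\tau_k(U_k)$ have the same joint moments up to order $2r$.

It remains to bound the contribution of $W_k$ for $k>k_0$. This set is a hypersurface of degree at most $dq^{k/4n}$. In the model, Khintchine's inequality gives
\begin{equation*}
\|\widetilde\tau_k(A)\|_{2r}\ll q^{-nk/2}\Big(\sqrt{k\,\#A(\F_{q^k})}+\sum_{i\leq k/2}\#A(\F_{q^i})\Big).
\end{equation*}
This is $O(\sqrt k)$ for every $A$, and $O(kdq^{-k/4})$ for $A=W_k$.

For the actual sums, $W_k$ has $O(d^nq^{k/4})$ roots by Corollary \ref{corBetti}. It is an $e_k$-set of dimension at most $n-1$. So Theorem \ref{thmT} gives $|\tau_k(W_k)|\ll d^nq^{-k/4}$ outside a set of $f$ of proportion at most $q^{-2\varepsilon d'}$. On that set we use $|\tau_k(W_k)|\leq N+|\tau_k(U_k)|$, whose $L^{2r}$ norm is $O(N)$. By H\"older's inequality,
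\begin{equation*}
\|\tau_k(W_k)\|_r\ll d^nq^{-k/4}+Nq^{-\varepsilon d'/r}.
\end{equation*}
Since $k_0\gg d$, both $\|\tau_k(W_k)\|_r$ and $\|\widetilde\tau_k(W_k)\|_r$ are $O(q^{-\gamma d})$ for some $\gamma=\gamma(r,\Delta)>0$. All the other factors have $L^r$ norm $O(N)$. The proposition follows from H\"older's inequality after decreasing $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Write $\widetilde\tau_k=v_k+v_k'+O(q^{-k/6})$, where $v_k$ and $v_k'$ come from the closed points of degrees $k$ and $k/2$. The torus has $k^{-1}q^{nk}(1+O(q^{-k/2}))$ closed points of degree $k$. So the $v_k$ with $k\geq1$ are independent and centered, and
\begin{equation*}
\E|v_k|^2=k(1+O(q^{-k/2})),\qquad\|v_k\|_r\ll\sqrt k .
\end{equation*}
We have $v_k'=0$ for odd $k$. For even $k$, we have $v'_k=1+O(q^{-k/4})$ if $p=2$, and $\|v_k'\|_r\ll\sqrt k\,q^{-k/4}$ if $p$ is odd.

(i) The variable $v_k/\sqrt k$ is a normalized sum of independent copies of $\xi_x$, whose number tends to infinity. So its moments tend to the Gaussian moments. By Proposition \ref{propModel}, the same holds for $\tau_k/\sqrt k$.

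(ii) By Theorem \ref{thmDL}, there are $N+O(d^{n-1})$ angles $\theta_j$, and
\begin{equation}\label{eqangles}
\sum_je^{2\pi ik\theta_j}=(-1)^n\tau_k+O(d^{n-1}q^{-|k|/2})\qquad(k\neq0).
\end{equation}
Poisson summation therefore gives
\begin{equation*}
\sum_j\sum_{l\in\Z}\phi(N(\theta_j+l))=\widehat\phi(0)+\frac{(-1)^n}{N}\sum_{k\neq0}\widehat\phi(k/N)\,\tau_k+O(1/d).
\end{equation*}
By Proposition \ref{propModel}, applied to all orders up to $2r$, we may replace $\tau_k$ by $\widetilde\tau_k$ when computing the first $r$ moments. The terms $v_k$ give a sum of independent centered variables, one for each closed point, each of size $O(1/N)$. Its cumulants of order at least three are $O(1/N)$. Its variance tends to
\begin{equation*}
4\,\E(\operatorname{Re}\xi_x)^2\int_0^\infty u\,\widehat\phi(u)^2du ,
\end{equation*}
where $\E(\operatorname{Re}\xi_x)^2$ is $1/2$ for odd $p$ and $1$ for $p=2$. The contribution of the terms $v'_k$ tends to $0$ for odd $p$, and to $(-1)^n\phi(0)/2$ for $p=2$. The remaining terms contribute $O(1/N)$.

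(iii) By Poisson summation and \eqref{eqangles}, the left side equals
\begin{equation*}
\widehat\phi(0)-\phi(0)+\frac1{N^2}\sum_{k\neq0}\widehat\phi(k/N)\,|\tau_k|^2+O(1/d).
\end{equation*}
By Proposition \ref{propModel} with $r=2$ and $r=4$, its first two moments may be computed in the model. There, replacing $|\widetilde\tau_k|^2$ by $|v_k|^2$ changes it by $O(N^{-1/2})$ in $L^2$. The resulting sum has variance $O(1/N)$ by independence. Its mean tends to $\widehat\phi(0)-\phi(0)+\int|u|\widehat\phi(u)\,du$. For $\sigma\leq1$, this is the stated integral by Plancherel's formula.
\end{proof}

\section{Appendix}

We prove Proposition \ref{propGeo}. For polynomials $G_1,\ldots,G_c$ in $y=(y_1,\ldots,y_c)$, write
\begin{equation}\label{eqBez}
G_i(y)-G_i(y')=\sum_{j=1}^cB_{ij}(y,y')(y_j-y'_j),\qquad\deg B_{ij}<\deg G_i,
\end{equation}
and put $\Bez(y,y')=\det(B_{ij})$. Then $\Bez(y,y)$ is the Jacobian determinant. Also $\Bez(y,y')=0$ if $y$ and $y'$ are distinct common zeros of the $G_i$. The following lemma is classical; see \cite{SS}.

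\begin{Lemma}\label{leBez}
Let $L$ be a field, and let $G_1,\ldots,G_c\in L[y]$ have degree at most $a$. Let $B$ be the product of the local rings of $L[y]/(G_1,\ldots,G_c)$ at some isolated points. Then $B$ is spanned by the polynomials of degree at most $ca$.
\end{Lemma}

\begin{proof}
We may assume that $L$ is algebraically closed. By Cramer's rule, the image of $\Bez$ in $B\otimes B$ is killed by each $y_j-y_j'$. So the map $\operatorname{Hom}_L(B,L)\to B$ given by $\lambda\mapsto(1\otimes\lambda)\Bez$ is $B$-linear. Each simple submodule of $\operatorname{Hom}_L(B,L)$ is spanned by evaluation at a point $b$. Its image $\Bez(y,b)$ generates the socle of the local ring at $b$, by Wiebe's theorem \cite{Wi}. So the map is injective, and hence bijective. Its image is spanned by polynomials of degree at most $ca$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propGeo}]
The case $c=0$ is trivial, so let $c\geq1$ and $\fp=I(Y)$. Choose general linear coordinates $(u,y)\in\A^m\times\A^c$ over $K$. Then $u$ extends to a finite, generically \'etale map of degree $D$ from the projective closure of $Y$ to $\mathbb P^m$. Let $Y_i$ be a geometric component of $Y$, of degree $D_i$. A polynomial of degree at most $t$ on $Y_i$ has trace and norm in $K[u]$, of degrees at most $t$ and $tD_i$.

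(i) Choose $u_0$ over which $Y$ is \'etale. Suppose that a polynomial of degree at most $t$ vanishes along $Y$ to order greater than $t$ at the $D$ points above $u_0$. Its norm from $Y_i$ vanishes at $u_0$ to order greater than $tD_i$, so it is zero. Hence the polynomial vanishes on $Y$. We have imposed $D\binom{t+m}{m}$ linear conditions, and this gives the upper bound.

For the lower bound we prove more. Let $\fq\supset\fp^2$ be a $\fp$-primary ideal such that $R_\fp/\fq R_\fp$ has length $\mu$. We claim that
\begin{equation}\label{eqlower}
\dim R_t/(\fq\cap R_t)\geq\mu D\binom{t-2ne+m}{m}\qquad(t\geq2ne).
\end{equation}
Let $A_1,\ldots,A_c$ be general $K$-linear combinations of elements of $\fp\cap R_e$. Since $Y$ has level $e$, each $Y_i$ is a component of their zero set. So the generic points of the $Y_i$ are isolated points of $\operatorname{Spec}K(u)[y]/(A_1^2,\ldots,A_c^2)$. The algebra $K(u)[y]/(\fq)$ has dimension $\mu D$ over $K(u)$, and it is a quotient of the product of the local rings at these points. By Lemma \ref{leBez}, it has a basis of monomials in $y$ of degree at most $2ne$. Their products with the monomials in $u$ of degree at most $t-2ne$ are linearly independent over $K$ modulo $\fq$. This proves \eqref{eqlower}, and the case $\fq=\fp$ completes (i).

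(ii) Let $t=5n^2e$. We first show that $\fp\cap R_t$ spans $\fp R_\fp/\fp^2R_\fp$ over the residue field. If not, it lies in a hyperplane. The preimage of this hyperplane in $R$ is an ideal $\fq$ as above, with $\mu=2$ and $\fq\cap R_t=\fp\cap R_t$. Then \eqref{eqlower} and the upper bound in (i) give
\begin{equation*}
2\binom{t-2ne+m}{m}\leq\binom{t+m}{m}.
\end{equation*}
This is false, because the ratio of the two binomial coefficients is at least $(1-2ne/t)^m\geq3/5$.

So there are $G_1,\ldots,G_c\in\fp\cap R_t$ that generate $\fp R_\fp$. Let $X$ be their zero set. Form $\Bez(u,y,y')$ as in \eqref{eqBez}, with $u$ as a parameter. It has total degree at most $ct$. View it as a polynomial in $y$ whose coefficients are functions of $(u,y')\in Y$, and take their traces down to $K[u]$. We obtain a polynomial $Q_0(u,y)$ of degree at most $ct$.

At a general point $(u_0,y_0)$ of $Y$, the value of $Q_0$ is the sum of $\Bez(u_0,y_0,y')$ over the points $(u_0,y')\in Y$. Only $y'=y_0$ contributes. It gives $\det(\partial G_i/\partial y_j)$, which is nonzero because $X$ coincides with $Y$ and is \'etale over $\A^m$ there.

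Now let $(u_0,y_0)\in X\setminus Y$. The function $\Bez(u,y_0,y')$ on $Y$ vanishes at every point above $u_0$. On each $Y_i$ it is therefore integral over the maximal ideal of $u_0$, and its trace vanishes at $u_0$ \cite[5.14 and 5.15]{AM}. So $Q_0$ vanishes on $X\setminus Y$.

The space of polynomials of degree at most $ct$ that vanish on $X\setminus Y$ is defined over $\F_q$. So it contains some $Q_1\in R_{ct}$ outside $\fp$. Let $Q$ be the product of $Q_1$ with a $c\times c$ minor of $(\partial G_i/\partial x_j)$ that is not in $\fp$. Then $\deg Q\leq2ct\leq C_0e$, and $X\cap\{Q\neq0\}$ is a smooth dense open subset of $Y$.

(iii) For $1\leq i\leq c$, let $\delta_i$ be the least $t$ such that $\fp\cap R_t$ generates an ideal of height at least $i$ in $R_\fp$. Put $\delta_0=1$, so that $\delta_0\leq\delta_1\leq\cdots\leq\delta_c\leq e$. Choose $P_1,\ldots,P_c$ in turn, with $P_i$ a general $K$-linear combination of elements of $\fp\cap R_{\delta_i}$. By prime avoidance, every geometric component of $Y$ is a component of their zero set. It remains to bound $\delta_1\cdots\delta_c$. We claim that
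\begin{equation}\label{eqchain}
H_Y(\delta_{i+1})\gg(\delta_{i+1}/\delta_i)^{n-i}H_Y(\delta_i)\qquad(0\leq i<c).
\end{equation}
This is clear if $\delta_{i+1}\leq8n\delta_i$. Otherwise choose a prime ideal of height at most $i$ that lies in $\fp$ and contains $\fp\cap R_{\delta_{i+1}-1}$. It contains $\fp\cap R_{\delta_i}$, so it has height exactly $i$ and is minimal over that set. It therefore defines a variety $W$ of level $\delta_i$ and dimension $n-i$, and $H_W(t)=H_Y(t)$ for $t<\delta_{i+1}$. Now \eqref{eqchain} follows from (i) applied to $W$.

Multiplying the inequalities \eqref{eqchain} gives $H_Y(\delta_c)\gg\delta_1\cdots\delta_c\,\delta_c^m$. By (i), we also have $H_Y(\delta_c)\ll D\delta_c^m$. Hence $\delta_1\cdots\delta_c\ll D$.
\end{proof}

\end{document}
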